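\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The continuum PAM at and below the half-Laplacian]{The continuum parabolic Anderson model with space-time noise, at and below the half-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nontrivial renormalized solutions of $\partial_tu=-(-\Delta)^{\alpha/2}u+\beta\xi u$ on $\R$, where $\xi$ is a space-time white noise, for all $\alpha$ in an interval $(\alpha_0,1]$. The equation is scaling-critical for the half-Laplacian and supercritical for $\alpha<1$. The solutions form a one-parameter family that does not depend on the mollification. For $\alpha<1$, one member of the family is scale invariant and non-Gaussian, and it describes the phase transition of the mollified model. We locate this transition exactly, prove extinction at the critical point, and show that the Lyapunov exponent vanishes there with critical exponent $\alpha/(1-\alpha)$.
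\end{abstract}

\maketitle

\section{Introduction}

For $\alpha\in(0,2)$, define $\Lambda=-(-\Delta)^{\alpha/2}$ on $\R$ by
\[
\widehat{\Lambda f}(k)=-|k|^\alpha\hat f(k),
\]
and put $P_t=\e^{t\Lambda}$. The case $\alpha=1$ is the half-Laplacian. Our subject is the fractional parabolic Anderson model (PAM)
\begin{equation}\label{eq:formal}
\partial_tu=\Lambda u+\beta\xi u,\qquad u(0,\cdot)=\underline u,
\end{equation}
in which $\xi$ is a Gaussian white noise in both space and time.

Dunlap \cite{D20}, following the method of \cite{HL15}, solved \eqref{eq:formal} for $\alpha=1$ when the noise is instead periodic in space and constant in time. That equation is singular but subcritical: the noise becomes weak on small scales, and it is enough to subtract a divergent constant. Subcriticality is the standing hypothesis of the pathwise theories of singular stochastic PDEs, and a basic question is whether a PAM can have a nontrivial solution without it. With space-time noise, dilating space by $L$ and time by $L^\alpha$ replaces $\beta^2$ by $L^{\alpha-1}\beta^2$. So \eqref{eq:formal} is subcritical for $\alpha>1$, where It\^o calculus solves it. It is critical for the half-Laplacian, and supercritical for $\alpha<1$. We will construct solutions in the critical case and in a range of supercritical cases.

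Let $\rho\ge0$ be smooth, even, supported in $[-\frac12,\frac12]$, and of integral one. Put $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$, and let $\xi_\eps$ be the convolution of $\xi$ with $\rho_\eps$ in space. For $b>0$ we consider the It\^o equation
\begin{equation}\label{eq:reg}
\partial_tu_\eps=\Lambda u_\eps+\beta\xi_\eps u_\eps,\qquad u_\eps(0,\cdot)=\underline u,\qquad \beta^2=b\,\eps^{1-\alpha}.
\end{equation}
The It\^o product already subtracts a divergent constant. The remaining renormalization is the choice of $b$, which is the coupling measured at the scale of the mollifier. Write $\mathcal M$ for the nonnegative Radon measures on $\R$ with the vague topology.

\begin{thm}\label{thm:main}
There is an $\alpha_0<1$, depending on $\rho$, with the following property. Let $\alpha\in(\alpha_0,1]$ and $\theta\in\R$, and take $b=b_\eps(\theta)$ as defined in \eqref{eq:bdef} below.
\begin{enumerate}
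\item For every bounded measurable $\underline u\ge0$, the solution $u_\eps$ converges in law in $\mathcal C([0,\infty);\mathcal M)$ as $\eps\to0$. The law of the limit $u^\theta$ does not depend on $\rho$.
\item The fundamental solutions of \eqref{eq:reg}, over any finite collection of time intervals, converge jointly in law as random measures on $\R^2$. The limits are independent over disjoint intervals and satisfy the Chapman--Kolmogorov equation \eqref{eq:CK}.
\item If $\underline u=1$ and $\varphi\in\mathcal C_{\mathrm c}$, then $\langle u^\theta(t),\varphi\rangle$ has mean $\int\varphi$, finite fourth moment, and variance
\[
\int_0^t\|P_s\varphi\|_{L^2}^2\,F_\theta(t-s)\,\dif s,
\]
where $F_\theta$ is the strictly positive function defined by \eqref{eq:F}. In particular $u^\theta$ is neither deterministic nor Gaussian.
\item If $\underline u=1$ and $L>0$, then $u^\theta(L^\alpha t,Lx)$ has the law of $u^{\theta_L}(t,x)$, where $\theta_L=L^{1-\alpha}\theta$ if $\alpha<1$ and $\theta_L=\theta+\frac1{2\pi}\log L$ if $\alpha=1$. Thus $u^0$ is scale invariant when $\alpha<1$.
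\end{enumerate}
Finally, there are constants $b_c,c_1>0$ and $c_2\in\R$ such that
\begin{equation}\label{eq:basymp}
\begin{aligned}
b_\eps(\theta)&=b_c+(c_1\theta+o(1))\eps^{1-\alpha}&&\text{if }\alpha<1,\\
1/b_\eps(\theta)&=\tfrac1{2\pi}\log(1/\eps)+c_2-\theta+o(1)&&\text{if }\alpha=1.
\end{aligned}
\end{equation}
\end{thm}

Our second theorem says that $b_c$ is the critical point of the model with a fixed mollifier, and identifies the order of the transition. We set $b_c=0$ when $\alpha=1$.

\begin{thm}\label{thm:transition}
Let $\alpha\in(\alpha_0,1]$, and let $u$ solve \eqref{eq:reg} with $\eps=1$, $\underline u=1$ and $b>0$.
\begin{enumerate}
\item If $b<b_c$, then $\sup_t\E u(t,0)^2<\infty$. If $b\ge b_c$, then $u(t,0)\to0$ in probability as $t\to\infty$.
\item Put $r(b)=(b-b_c)^{\alpha/(1-\alpha)}$ if $\alpha<1$, and $r(b)=\e^{-2\pi/b}$ if $\alpha=1$. There are $c,C,\eta>0$ such that, for all $b\in(b_c,b_c+\eta)$,
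\[
\lim_{t\to\infty}\PP\left(-Cr(b)\le t^{-1}\log u(t,0)\le-cr(b)\right)=1.
\]
\end{enumerate}
\end{thm}

The case $\alpha=1$ scales like the stochastic heat equation in two dimensions. There the critical window was found in \cite{BC98}, and higher moments were controlled in \cite{CSZ19,GQT21}. The limit, called the critical stochastic heat flow, was constructed by Caravenna, Sun and Zygouras \cite{CSZ23} and characterized by Tsai \cite{T24}. For polymers with Cauchy jumps, couplings below the critical window were treated in \cite{CSZ17}, and the logarithm of the free energy was found to leading order in \cite{W18}. The two-dimensional counterpart of Theorem~\ref{thm:transition}(2) for $\alpha=1$ is in \cite{BCT25}. For time-independent noise at the critical scaling, Gaussian fluctuations at weak coupling are studied in \cite{GR26,DS26}.

The main new case is $\alpha<1$. We know of no earlier construction of a non-Gaussian, scale-invariant solution of a supercritical stochastic heat equation on Euclidean space. Renormalization group calculations predict such a fixed point for the KPZ roughening transition in dimension $d$ slightly above $2$, with correlation length exponent $1/(d-2)$ \cite{DK92,Las95}. See \cite{DG89} for hierarchical lattices. Here $1-\alpha$ takes the place of $d-2$, much as in \cite{BMS03}. The existence of a weak disorder phase for stable polymers goes back to \cite{C07}. Theorem~\ref{thm:transition} contrasts with the behavior of the nearest-neighbor polymer in $d\ge3$. Under suitable assumptions on the environment, the critical point of that model lies strictly beyond the $L^2$ threshold \cite{BT10,BGH11,BS11}, weak disorder holds at the critical point \cite{JL24}, and the free energy vanishes faster than any power \cite{L25}. All three statements fail here.

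Our proof rests on one observation. When $b$ is tuned as in \eqref{eq:basymp}, the dimensionless strength of the interaction between two replicas is $O(1-\alpha)$ at all small scales, even though the pair is at the threshold of binding. We prove this in Section~\ref{sec:two} by the Birman--Schwinger method for point interactions \cite{AGHH05}. In Section~\ref{sec:moments} we use it to sum the interactions of four replicas, with a decomposition of the kind used in \cite{CSZ19,GQT21,CZ23}. In Section~\ref{sec:replace} we deduce convergence from a Lindeberg argument over short time intervals, an idea taken from \cite{T24} (see also \cite{CSZ23}). We compare with Gaussian operators whose moments are dominated by those of the model itself, so only second moments have to converge. Section~\ref{sec:transition} proves Theorem~\ref{thm:transition}. It uses fractional moments as in \cite{L10}, and raises $\theta$ by adding an independent noise as in \cite{CT25}.

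We do not determine the best $\alpha_0$. In view of the results for $d=3$, whose return probabilities match $\alpha=2/3$, we do not expect the theorems to hold for all $\alpha<1$. Our convergence is in law only, and we use throughout that the noise is white in time.

\section{Preliminaries and notation}\label{sec:prelim}

From now on $\alpha\in[\frac34,1]$ and $\kappa=1/\alpha-1\in[0,\frac13]$. The value of a constant may differ between occurrences. Constants written $C_\rho$ depend only on $\rho$, and in particular not on $\alpha$ or $\theta$. Constants written $c$ or $C$ may depend on fixed parameters, but not on $\eps$. We put
\[
R=\rho*\rho,\qquad R_\eps=\eps^{-1}R(\cdot/\eps),\qquad V=\beta^2R_\eps .
\]
Then $V$ is supported in $[-\eps,\eps]$, $\int V=\beta^2$, and $\|V\|_{L^\infty}=V(0)=bR(0)\eps^{-\alpha}$.

\subsection{The fractional heat kernel}
The kernel of $P_t$ is $p_t(x)=t^{-1/\alpha}p_1(t^{-1/\alpha}x)$. Fourier inversion gives $p_t\le t^{-1-\kappa}$. We also use the standard bounds
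\begin{equation}\label{eq:kernel}
C^{-1}(1+|x|)^{-1-\alpha}\le p_1(x)\le C(1+|x|)^{-1-\alpha},
\end{equation}
which hold with one constant for all $\alpha\in[\frac34,1]$; see \cite{K00}.

\subsection{The Feynman--Kac formula}
Let $X,X^0,X^1,\dots$ be independent processes with generator $\Lambda$, independent of $\xi$. We write $\sP,\sE$ for their law and expectation, with initial densities as subscripts, and reserve $\PP,\E$ for the noise. For $J=[s,t]$, define
\[
\mathcal E_J(X)=\exp\left\{\beta\int_J\xi_\eps(r,X_r)\,\dif r-\tfrac12V(0)|J|\right\},\qquad
Z_{s,t}\psi(x)=\sE[\mathcal E_J(X)\psi(X_t)\mid X_s=x],
\]
and $Z_{s,t}(\varphi,\psi)=\langle\varphi,Z_{s,t}\psi\rangle$. This is the fundamental solution of \eqref{eq:reg}, in the sense that $\langle u_\eps(t),\psi\rangle=Z_{0,t}(\underline u,\psi)$.

The operators $Z_{s,t}$ have nonnegative kernels and mean $P_{t-s}$. They are stationary, independent over disjoint intervals, and satisfy $Z_{s,t}=Z_{s,r}Z_{r,t}$. Their law is invariant under time reversal, which exchanges $\varphi$ and $\psi$. Jensen's inequality gives $\E\|Z_{s,t}\psi\|_{L^2}^2\le\e^{V(0)(t-s)}\|\psi\|_{L^2}^2$. At fixed $b$ we have the scaling relation
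\begin{equation}\label{eq:scaling}
u_\eps(L^\alpha t,Lx)\overset{\mathrm{law}}{=}u_{\eps/L}(t,x)\qquad(\underline u=1).
\end{equation}

For a pair $I=\{i,j\}$, put $V_I(r)=V(X^i_r-X^j_r)$ and $\ell_I(J)=\int_JV_I$. Then
\begin{equation}\label{eq:w}
\E\prod_{i=1}^n\mathcal E_J(X^i)=w(J):=\prod_I\e^{\ell_I(J)}=\sum_{\mathcal G}\prod_{I\in\mathcal G}(\e^{\ell_I(J)}-1),
\end{equation}
where $\mathcal G$ runs over all graphs on $\{1,\dots,n\}$. By inclusion-exclusion,
\begin{equation}\label{eq:wo}
\E\prod_{i=1}^n(\mathcal E_J(X^i)-1)=w^\circ(J),
\end{equation}
where $w^\circ(J)$ is the same sum restricted to graphs with no isolated vertex.

\section{The two-particle problem}\label{sec:two}

By \eqref{eq:w}, $Q^\eps_t=\E Z_{0,t}^{\otimes2}$ is the semigroup on $L^2(\R^2)$ generated by $\Lambda\otimes1+1\otimes\Lambda+V(x_1-x_2)$. Take the Fourier transform in $(x_1+x_2)/2$, with dual variable $q$. The generator becomes the direct integral of the operators $-H_q$ on $L^2(\R)$, where
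\[
H_q=\omega_q(-\mathrm i\partial)-V,\qquad \omega_q(k)=|k+q/2|^\alpha+|k-q/2|^\alpha .
\]
We write $H=H_0=-2\Lambda-V$. Since $\alpha\le1$, we have $\omega_q(k)\ge|k|^\alpha$ and $|\omega_q(k)-2|k|^\alpha|\le2|q|^\alpha$. Hence, for $\lambda\ge0$,
\begin{equation}\label{eq:symbol}
\left|\frac1{\lambda+\omega_q(k)}-\frac1{2|k|^\alpha}\right|\le\frac{\lambda+|q|^\alpha}{|k|^{2\alpha}}.
\end{equation}

\subsection{The renormalized coupling}
Let $v=\sqrt R$, a unit vector in $L^2([-1,1])$. Let $B(\lambda,q)$ be the self-adjoint operator on this space with kernel
\[
\frac{v(x)v(y)}{2\pi}\int\frac{\cos(k(x-y))-\one\{|k|\le1\}}{\lambda+\omega_q(k)}\,\dif k,
\]
and put $B_0=B(0,0)$. On $|k|\le1$ the numerator is at most $2k^2$ in absolute value. The region $|k|>1$ contributes a bounded Fourier multiplier, multiplied on both sides by $v$. Using \eqref{eq:symbol} for the difference, we get
\begin{equation}\label{eq:B}
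\|B(\lambda,q)\|\le1+R(0),\qquad\|B(\lambda,q)-B_0\|\le(1+R(0))(\lambda+|q|^\alpha).
\end{equation}
Put $b_*=1/(4+4R(0))$ and
\[
\mu(b)=b\,\langle v,(1-bB_0)^{-1}v\rangle,\qquad0\le b\le b_*.
\]
This function is smooth, and $\mu'(b)=\|(1-bB_0)^{-1}v\|^2\in[\frac12,2]$.

Let $\chi=1$ if $\alpha<1$, and $\chi(k)=\one\{|k|\ge1\}$ if $\alpha=1$. For $\eps\in(0,1]$ define
\[
C_\eps=\frac1{2\pi}\int_{|k|\le1/\eps}\frac{\chi(k)}{2|k|^\alpha}\,\dif k=
\begin{cases}\dfrac{\eps^{\alpha-1}}{2\pi(1-\alpha)},&\alpha<1,\\[2mm]\dfrac1{2\pi}\log\dfrac1\eps,&\alpha=1.\end{cases}
\]
We always assume that $2\pi(1-\alpha)<b_*/2$. For small $\eps$, we can then define $b=b_\eps(\theta)\in(0,b_*)$ by
\begin{equation}\label{eq:bdef}
\frac{\eps^{\alpha-1}}{\mu(b)}=C_\eps-\theta .
\end{equation}
Define $b_c$ by $\mu(b_c)=2\pi(1-\alpha)$, so that $b_\eps(0)=b_c$ when $\alpha<1$. Taylor expansion of $\mu$ gives \eqref{eq:basymp}. We also have
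\begin{equation}\label{eq:bprops}
b_\eps(\theta)=b_{\eps/L}(\theta_L),\qquad\lim_{\eps\to0}\frac{b_\eps(\theta)-b_\eps(0)}{b_\eps(0)-b_\eps(-1)}=\theta .
\end{equation}
The first identity is immediate from \eqref{eq:bdef}. The second holds because $\partial_\theta b_\eps=\eps^{1-\alpha}\mu(b_\eps)^2/\mu'(b_\eps)$, and the ratio of the values of this expression at two points of a compact set of $\theta$ tends to $1$ uniformly.

The limit will be expressed through the function
\[
\Phi(\lambda,q)=\frac1{2\pi}\int\left(\frac{\chi(k)}{2|k|^\alpha}-\frac1{\lambda+\omega_q(k)}\right)\dif k .
\]
Direct integration gives
\begin{equation}\label{eq:Phi}
\Phi(\lambda,0)=\frac{\lambda^\kappa}{2^{1/\alpha}\alpha\sin\pi\kappa}\ge\frac{\lambda^\kappa}{8\kappa}\quad(\alpha<1),\qquad\Phi(\lambda,0)=\frac1{2\pi}\log\frac\lambda2\quad(\alpha=1).
\end{equation}

Let $G=G_{\lambda,q}$ denote both the operator $(\lambda+\omega_q(-\mathrm i\partial))^{-1}$ and its convolution kernel, which lies in $L^2$. Put $Af(x)=v(x)f(\eps x)$. Then $A^*A$ is multiplication by $R_\eps$, and $A^*v=R_\eps$. The operator $K=AGA^*\ge0$ has kernel $v(x)G(\eps(x-y))v(y)$.

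\begin{lem}\label{lem:BS}
Suppose that $b\in(0,b_*]$, $\eps\in(0,1]$ and $\theta$ satisfy \eqref{eq:bdef}. For $\lambda>0$ and $q\in\R$ there is a real number $D=D_\eps(\lambda,q)$ such that
\begin{equation}\label{eq:D}
|D-(\Phi(\lambda,q)-\theta)|\le C_\rho\,\eps^{2\alpha-1}(\lambda+|q|^\alpha),
\end{equation}
and such that $\|\beta^2K\|<1$ if and only if $D>0$. In that case $H_q+\lambda$ is positive and invertible. Moreover, with $\mathsf T=\beta^2(1-\beta^2K)^{-1}$,
\begin{equation}\label{eq:T}
(H_q+\lambda)^{-1}=G+GA^*\mathsf TAG,\qquad\langle v,\mathsf Tv\rangle=1/D,\qquad\|\mathsf T\|\le C_\rho/D .
\end{equation}
\end{lem}

\begin{proof}
Rescaling the Fourier integral for $G$ shows that
\[
\beta^2K=\beta^2\gamma\,v\otimes v+bB,\qquad\gamma=\frac1{2\pi}\int_{|k|\le1/\eps}\frac{\dif k}{\lambda+\omega_q(k)},\qquad B=B(\eps^\alpha\lambda,\eps q).
\]
Here $\|bB\|\le\frac14$. Put $v'=(1-bB)^{-1}v$ and $a=\langle v,v'\rangle\in[\frac45,\frac43]$, and define $D=(\beta^2a)^{-1}-\gamma$. The operator $1-\beta^2K$ is a rank-one perturbation of $1-bB$. It is strictly positive exactly when $\beta^2\gamma a<1$, that is, when $D>0$. In that case
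\[
\mathsf T=\beta^2(1-bB)^{-1}+\frac{\beta^2\gamma}{aD}\,v'\otimes v' .
\]
This gives $\langle v,\mathsf Tv\rangle=1/D$. It also gives the norm bound, since $\beta^2a\le1/D$ and $\beta^2\gamma a<1$. Positivity of $H_q+\lambda=G^{-1}-\beta^2A^*A$ and the resolvent formula follow from the Neumann series, as $\|G^{1/2}A^*AG^{1/2}\|=\|K\|$.

By \eqref{eq:bdef},
\[
D=\eps^{\alpha-1}\left(\frac1{ba}-\frac1{\mu(b)}\right)+(C_\eps-\gamma)-\theta .
\]
The resolvent identity bounds $|1/(ba)-1/\mu(b)|$ by $C_\rho\|B-B_0\|$, which is at most $C_\rho\eps^\alpha(\lambda+|q|^\alpha)$ by \eqref{eq:B}. Integrating \eqref{eq:symbol} over $|k|>1/\eps$ gives $|C_\eps-\gamma-\Phi(\lambda,q)|\le\eps^{2\alpha-1}(\lambda+|q|^\alpha)$. This proves \eqref{eq:D}.
\end{proof}

The next lemma provides the small parameter of the paper.

\begin{lem}\label{lem:small}
For each $\delta>0$ there is an $\alpha_0<1$, depending only on $\delta$ and $\rho$, with the following property. For $\alpha\in(\alpha_0,1]$ and $\theta\in\R$ there is a $\lambda_0\ge1$ such that, for all small $\eps$,
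\[
D_\eps(\lambda,0)\ge\lambda^\kappa/\delta\qquad\text{whenever }\lambda_0\le\lambda\le\eps^{-\alpha}.
\]
\end{lem}

\begin{proof}
If $\lambda\le\eps^{-\alpha}$, then $\eps^{2\alpha-1}\lambda=\lambda^\kappa(\eps^\alpha\lambda)^{1-\kappa}\le\lambda^\kappa$. So $D_\eps(\lambda,0)\ge\Phi(\lambda,0)-C_\rho\lambda^\kappa-\theta$ by \eqref{eq:D}. We now apply \eqref{eq:Phi}. Choose $\alpha_0$ so that $1/(8\kappa)\ge C_\rho+2/\delta$ for $\alpha\in(\alpha_0,1)$. For such $\alpha$, take $\lambda_0$ with $\lambda_0^\kappa\ge\delta|\theta|$. For $\alpha=1$, take $\lambda_0$ with $\Phi(\lambda_0,0)\ge C_\rho+\theta+1/\delta$.
\end{proof}

We will fix $\delta$, depending only on $\rho$, in the proof of Proposition~\ref{prop:moments}. This fixes $\alpha_0$. Unless we say otherwise, $\alpha\in(\alpha_0,1]$, $b=b_\eps(\theta)$, and $\eps$ is small enough that Lemma~\ref{lem:small} applies and $2\lambda_0\le\eps^{-\alpha}$.

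\subsection{The weight of an interacting pair}
Put $h_r=\e^{-rH}V$, and define measures on $[0,\infty)$ by
\[
U(\dif r)=\beta^2\delta_0(\dif r)+\langle V,h_r\rangle\,\dif r,\qquad
\overline U(\dif r)=\eps V(0)\Big(\delta_0(\dif r)+\sup_{|y|\le\eps}h_r(y)\,\dif r\Big).
\]

\begin{lem}\label{lem:U}
In the setting of Lemma~\ref{lem:BS}, if $D=D_\eps(\lambda,0)>0$, then
\[
\int\e^{-\lambda r}U(\dif r)=1/D,\qquad\int\e^{-\lambda r}\,\overline U(\dif r)\le C_\rho/D .
\]
\end{lem}

\begin{proof}
Since $V=\beta^2A^*v$, the first integral is $\beta^2+\beta^4\langle v,K(1-\beta^2K)^{-1}v\rangle=\langle v,\mathsf Tv\rangle=1/D$.

For the second, note that $\eps V(0)=\beta^2R(0)$ and $\eps^\alpha V(0)\le\frac14$. For $r\le\eps^\alpha$ we have $h_r\le2V(0)$, so $\overline U([0,\eps^\alpha])\le C_\rho\beta^2\le C_\rho/D$. For $r>\eps^\alpha$, the Feynman--Kac formula gives
\[
P_{2\eps^\alpha}h_{r-\eps^\alpha}\le h_r\le2P_{2\eps^\alpha}h_{r-\eps^\alpha}.
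\]
By \eqref{eq:kernel}, the values of the left side on $[-\eps,\eps]$ agree up to an absolute factor. Hence $\sup_{|y|\le\eps}h_r(y)\le C_\rho\beta^{-2}\langle V,h_r\rangle$, and so $\overline U\le C_\rho U$ on $(\eps^\alpha,\infty)$.
\end{proof}

\subsection{Stability of the second moments}

\begin{prop}\label{prop:Q}
As $\eps\to0$, $Q^\eps_t$ converges strongly on $L^2(\R^2)$ to an operator $Q_t$ that depends only on $\alpha$, $\theta$ and $t$.
\end{prop}

\begin{proof}
We have
\[
G_{\lambda,q}(x)=\int_0^\infty\!\!\int\e^{-\lambda t-\mathrm iqz}p_t(z+x/2)p_t(z-x/2)\,\dif z\,\dif t,
\]
so $|G_{\lambda,q}|\le G_{\lambda,0}$ pointwise. Thus the kernel of $K$ at $q$ is dominated by its kernel at $0$. By Lemma~\ref{lem:BS} and the Neumann series for $\langle v,\mathsf Tv\rangle$, we get $D_\eps(\lambda,q)\ge D_\eps(\lambda,0)\ge\lambda^\kappa/\delta$ in the range of Lemma~\ref{lem:small}. In particular $H_q\ge-\lambda_0$ for all $q$.

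Fix $\lambda>\lambda_0$ and $q$. Translations are continuous in $L^2$, so $AG$ converges in norm to the operator $f\mapsto\langle G,f\rangle v$. By \eqref{eq:D} and \eqref{eq:T},
\[
(H_q+\lambda)^{-1}\longrightarrow G+\frac{G\otimes G}{\Phi(\lambda,q)-\theta}
\]
in norm, and the denominator is positive. Dominated convergence in $q$ gives strong convergence of the resolvents on $L^2(\R^2)$. The limit is injective because it dominates the free resolvent. We conclude by the Trotter--Kato theorem \cite[Section IX.2]{Kato}: if self-adjoint operators have a common lower bound, and their resolvents converge strongly to an injective limit, then their semigroups converge strongly to the semigroup with that resolvent.
\end{proof}

By \eqref{eq:D}, Lemma~\ref{lem:U} and the continuity theorem for Laplace transforms, $U([0,r])$ converges for almost every $r$ to a nondecreasing function $F_\theta(r)$. It is determined by
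\begin{equation}\label{eq:F}
\int_0^\infty\e^{-\lambda r}F_\theta(r)\,\dif r=\frac1{\lambda(\Phi(\lambda,0)-\theta)},\qquad\lambda>\lambda_0 .
\end{equation}
For example, if $\alpha<1$, then $F_0(r)=2^{1/\alpha}\alpha\sin(\pi\kappa)\,r^\kappa/\Gamma(1+\kappa)$.

\begin{lem}\label{lem:var}
For bounded probability densities $\varphi,\varphi'$, we have
\begin{equation}\label{eq:var}
\lim_{\eps\to0}\sE_{\varphi,\varphi'}[w([0,t])-1]=\int_0^t\langle\varphi,P_{2s}\varphi'\rangle F_\theta(t-s)\,\dif s .
\end{equation}
For all $b$ and $\eps$,
\begin{equation}\label{eq:varbound}
\Var Z_{0,t}(\varphi,1)\le t\,\|\varphi\|_{L^2}^2\,U([0,t]).
\end{equation}
Moreover, $F_\theta>0$ on $(0,\infty)$, $F_0\ge F_{-1}$, and $\int_0^1(F_0-F_{-1})>0$.
\end{lem}

\begin{proof}
Let $f_s$ be the density of $X^1_s-X^2_s$. These densities are equicontinuous and bounded by $\|\varphi\|_{L^2}\|\varphi'\|_{L^2}$, and $f_s(0)=\langle\varphi,P_{2s}\varphi'\rangle$. Duhamel's formula gives
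\[
\sE_{\varphi,\varphi'}[w([0,t])-1]=\int_0^t\langle f_s,V\e^{-(t-s)H}1\rangle\,\dif s .
\]
The function $V\e^{-rH}1\ge0$ is supported in $[-\eps,\eps]$ and has integral $U([0,r])$. This proves \eqref{eq:varbound}. It also proves \eqref{eq:var} by dominated convergence, since $U([0,r])\le\delta\e^{\lambda_0r}$.

We have $F_0\ge F_{-1}$ because $U$ increases with $b$. The Laplace transforms of $F_\theta$ and of $F_0-F_{-1}$ are bounded below by a power of $\lambda$ as $\lambda\to\infty$. So neither function vanishes almost everywhere on a neighborhood of $0$.
\end{proof}

\section{Moment estimates}\label{sec:moments}

Here we bound the moments of order at most four. We also show that it is costly for all four particles to interact during a given short interval.

\begin{prop}\label{prop:moments}
Let $T,M\ge1$ and $n\le4$, and let $\varphi_1,\dots,\varphi_n$ be probability densities bounded by $M$. There is a constant $C$, depending only on $T,M,\alpha,\theta,\rho$, such that for all small $\eps$,
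\begin{equation}\label{eq:mom}
\sE_{\varphi_1,\dots,\varphi_n}w([0,T])\le C .
\end{equation}
If $n=4$ and $J=[s,s+\tau]\subset[0,T]$, then also
\begin{equation}\label{eq:window}
\sE_{\varphi_1,\dots,\varphi_4}\big[w([0,s])\,w^\circ(J)\,w([s+\tau,T])\big]\le C\tau^{3/2}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: blocks.} Expand
\[
w([0,T])=\sum_{k\ge0}\ \sum_{I_1,\dots,I_k}\int_{0<t_1<\dots<t_k<T}\prod_{j=1}^kV_{I_j}(t_j)\,\dif t .
\]
Call $t_j$ a collision with mark $I_j$, and call a maximal run of consecutive collisions with the same mark a block. Summing over the interior collisions, a block with mark $I$, starting time $\sigma$ and duration $r$ has weight
\begin{equation}\label{eq:block}
V_I(\sigma)\Big(\delta_0(\dif r)+\e^{\ell_I([\sigma,\sigma+r])}V_I(\sigma+r)\,\dif r\Big)\dif\sigma .
\end{equation}
Consider the terms with $m$ blocks. Relabel so that block $i$ has mark $I_i$, where $I_{i+1}\ne I_i$. Let it start at $\sigma_i$ and end at $\sigma_i'=\sigma_i+r_i$, and let $g_i=\sigma_{i+1}-\sigma_i'$ be the gap after it.

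The weight in \eqref{eq:window} is the part of the expansion in which every particle collides during $J$. At least two different marks then occur in $J$. So $m\ge2$, and
\begin{equation}\label{eq:constraint}
\sigma_j'\in J\quad\text{and}\quad g_j\le\tau\qquad\text{for some }1\le j\le m-1 .
\end{equation}

\emph{Step 2: integration in space.} Fix the marks and all the times $\sigma_i,r_i$. We take the expectation one block at a time, beginning with the last. Let $y_i$ be the difference of the positions of the two particles of $I_i$ at time $\sigma_i$. By the Markov property, the expectation of \eqref{eq:block} for block $i$, given all paths up to $\sigma_i$, is
\[
V(y_i)\big(\delta_0(\dif r_i)+h_{r_i}(y_i)\,\dif r_i\big)\,\dif\sigma_i\le\eps^{-1}\one\{|y_i|\le\eps\}\,\overline U(\dif r_i)\,\dif\sigma_i .
\]

If $i\ge3$, choose a particle $l\in I_i\setminus I_{i-1}$. Condition on all paths up to $\sigma'_{i-2}$, and on all paths other than $X^l$ up to $\sigma_i$. This determines the weights of blocks $1,\dots,i-1$. The conditional density of $X^l_{\sigma_i}$ is at most $(\sigma_i-\sigma'_{i-2})^{-1-\kappa}$. Since $\eps^{-1}=(\eps^\alpha)^{-1-\kappa}$, the conditional expectation of $\eps^{-1}\one\{|y_i|\le\eps\}$ is at most
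\[
\min\{2(\sigma_i-\sigma'_{i-2})^{-1-\kappa},\eps^{-1}\}\le8\,(g_{i-2}+r_{i-1}+g_{i-1}+\eps^\alpha)^{-1-\kappa}.
\]
If $i\le2$, some particle of $I_i$ belongs to no earlier block. Its position at time $\sigma_i$ is independent of the other paths and has density at most $M$. The corresponding bound is then $2M$.

Put $\widetilde U(\dif r)=\e^{-\lambda_0r}\,\overline U(\dif r)$. Since $\sum r_i\le T$, the terms with the given marks contribute at most
\begin{equation}\label{eq:scalar}
4M^2\e^{\lambda_0T}\int\prod_{i=2}^{m-1}\frac{8}{(g_{i-1}+r_i+g_i+\eps^\alpha)^{1+\kappa}}\ \dif\sigma_1\prod_{i=1}^m\widetilde U(\dif r_i)\prod_{i=1}^{m-1}\dif g_i ,
\end{equation}
where all variables range over $[0,T]$.

\emph{Step 3: integration in time.} For $z\ge2\eps^\alpha$, apply Lemmas~\ref{lem:small} and~\ref{lem:U} with $\lambda=\lambda_0+1/z$. This gives $\widetilde U([0,z])\le C_\rho\delta z^\kappa$. Decomposing dyadically, we find for $g>0$ and $z=g+\eps^\alpha$ that
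\begin{equation}\label{eq:hilbert}
\int\frac{\widetilde U(\dif r)}{(g+r+\eps^\alpha)^{1+\kappa}}\le\sum_{k\ge0}\frac{\widetilde U([0,2^{k+1}z])}{(2^kz)^{1+\kappa}}\le\frac{C_\rho\delta}{g}.
\end{equation}

Let $m\ge2$, and impose \eqref{eq:constraint} in \eqref{eq:scalar} for a given $j$. The integrand does not depend on $\sigma_1$, so integrating first over $\sigma_1$ gives a factor of at most $\tau$. The integrals over $r_1$ and $r_m$ give a constant. By \eqref{eq:hilbert}, the remaining $r_i$ give $\prod_{i=2}^{m-1}C_\rho\delta/(g_{i-1}+g_i)$. To integrate the gaps, insert the factor $(T/g_1)^{1/4}(T/g_{m-1})^{1/4}\ge1$ and use
\[
\int_0^\infty\frac{(g')^{-1/4}}{g+g'}\,\dif g'=\pi\sqrt2\,g^{-1/4}
\]
repeatedly, working from both ends towards $g_j$. We obtain the bound
\[
C(C_\rho\delta)^{m-2}\,\tau\int_0^\tau g_j^{-1/2}\,\dif g_j=2C(C_\rho\delta)^{m-2}\tau^{3/2}.
\]
There are at most $m6^m$ choices of $j$ and of the marks. We now fix $\delta$ so that $6C_\rho\delta\le\frac12$. Summing over $m$ gives \eqref{eq:window}.

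If $J=[0,T]$, then \eqref{eq:constraint} holds for every term with $m\ge2$, so the same computation bounds these terms in \eqref{eq:mom}. The term $m=0$ is $1$, and the terms with $m=1$ are bounded by \eqref{eq:scalar}.
\end{proof}

Any $\varphi$ with $\|\varphi\|_{L^1}+\|\varphi\|_{L^\infty}\le1$ is dominated in absolute value by a probability density bounded by $2$. So \eqref{eq:w}, \eqref{eq:wo} and Proposition~\ref{prop:moments} give, for $s+\tau\le t\le T$,
\begin{equation}\label{eq:fourth}
\begin{aligned}
\E Z_{0,t}(\varphi,\psi)^4&\le C\|\varphi\|_{L^1\cap L^\infty}^4\|\psi\|_{L^\infty}^4,\\
\E\langle\varphi,Z_{0,s}(Z_{s,s+\tau}-P_\tau)Z_{s+\tau,t}\psi\rangle^4&\le C\tau^{3/2}\|\varphi\|_{L^1\cap L^\infty}^4\|\psi\|_{L^\infty}^4 .
\end{aligned}
\end{equation}
By time reversal, the same bounds hold with the norms of $\varphi$ and $\psi$ exchanged.

\section{The replacement argument}\label{sec:replace}

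Fix an orthonormal basis $(e_i)$ of $L^2(\R)$ consisting of functions in $\mathcal C_{\mathrm c}$. Let $\Pi_m$ be the orthogonal projection onto the span of the first $m$ of them.

\begin{prop}\label{prop:fdd}
Given finitely many times $s_a<t_a$ and functions $\varphi_a,\psi_a\in L^1\cap L^\infty$, the random variable $S_\eps=\sum_aZ_{s_a,t_a}(\varphi_a,\psi_a)$ converges in law as $\eps\to0$. The limit does not depend on $\rho$.
\end{prop}

\begin{proof}
Partition $[\min s_a,\max t_a]$ into intervals $J_1,\dots,J_N$ of lengths $\tau_j\le\tau$, with every $s_a$ and $t_a$ among the endpoints. Let $Z_j$ be the fundamental solution over $J_j$, so each $Z_{s_a,t_a}$ is a product of consecutive $Z_j$. Define $S_\eps^m$ by replacing each $Z_j$ with $\Pi_mZ_j\Pi_m$. It is a polynomial in the independent arrays $(Z_j(e_i,e_{i'}))_{i,i'}$, and it is affine in each array. Define $\widetilde S_\eps^m$ by replacing these arrays with independent Gaussian arrays that have the same means and covariances. We use the same infinite Gaussian arrays for all $m$.

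\emph{Step 1: truncation.} Consider one summand of $S_\eps$, and two versions of it formed with projections $\Pi,\Pi'\in\{\Pi_m,1\}$. By independence, the expectation of their product is
\[
\Big\langle\varphi_a^{\otimes2},\ \prod_j\big[(\Pi\otimes\Pi')\,Q^\eps_{\tau_j}\,(\Pi\otimes\Pi')\big]\psi_a^{\otimes2}\Big\rangle .
\]
As $m\to\infty$, the four choices of $(\Pi,\Pi')$ have the same limit. By Proposition~\ref{prop:Q}, this remains true if we let $\eps\to0$ first. Therefore $S^m_\eps\to S_\eps$ in $L^2(\PP)$ for each $\eps$, and
\begin{equation}\label{eq:trunc}
\lim_{m\to\infty}\limsup_{\eps\to0}\|S_\eps^m-S_\eps\|_{L^2(\PP)}=0 .
\end{equation}
The second moment of a polynomial that is affine in each array depends only on the means and covariances of the arrays. Hence
\begin{equation}\label{eq:isometry}
\|\widetilde S_\eps^m-\widetilde S_\eps^{m'}\|_{L^2(\PP)}=\|S_\eps^m-S_\eps^{m'}\|_{L^2(\PP)} .
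\end{equation}

\emph{Step 2: replacement.} Let $f$ be bounded, with three bounded derivatives. We claim that
\begin{equation}\label{eq:lindeberg}
\limsup_{m\to\infty}|\E f(S_\eps^m)-\E f(\widetilde S_\eps^m)|\le C\tau^{1/8},
\end{equation}
with $C$ independent of $\eps$ and of the partition. Replace the arrays one at a time. At the $j$th step, the variables to be compared have the form $S'+\Delta$ and $S'+\widetilde\Delta$. Here $S'$ depends only on the other arrays, and $\Delta,\widetilde\Delta$ are the same linear function of the centered $j$th array, original or Gaussian. Given the other arrays, the first two moments of $\Delta$ and $\widetilde\Delta$ agree. By Taylor's theorem, the error at this step is at most $C(\E|\Delta|^3+\E|\widetilde\Delta|^3)$.

Let $\Delta_a$ be the part of $\Delta$ or $\widetilde\Delta$ coming from summand $a$. It vanishes unless $J_j\subset[s_a,t_a]$, and then
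\begin{equation}\label{eq:hybrid}
\E\Delta_a^4=\Big\langle\varphi_a^{\otimes4},\ \prod_{J_i\subset[s_a,t_a]}\big[\Pi_m^{\otimes4}N_i\Pi_m^{\otimes4}\big]\psi_a^{\otimes4}\Big\rangle .
\end{equation}
The operator $N_i$ is the expectation over four paths on $J_i$, with a nonnegative weight that we now identify.
\begin{itemize}
\item For an original array, the weight is $w(J_i)$ if $i\ne j$, and $w^\circ(J_j)$ if $i=j$.
\item For a Gaussian array, Wick's formula shows that the weight is the sum in \eqref{eq:w} restricted to graphs whose edges are pairwise disjoint. If $i=j$, it is further restricted to perfect matchings.
\end{itemize}
Each Gaussian weight is thus at most the corresponding original weight.

For fixed $\eps$ the operators $N_i$ are bounded on $L^2(\R^4)$, so the projections in \eqref{eq:hybrid} disappear as $m\to\infty$. The limit is a path expectation. We bound it by taking absolute values of $\varphi_a,\psi_a$ and using the original weights everywhere. By \eqref{eq:window}, it is at most $C\tau_j^{3/2}$. So in the limit $m\to\infty$ the error at step $j$ is at most $C\tau_j^{9/8}$. Summing over $j$ proves \eqref{eq:lindeberg}.

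\emph{Step 3: conclusion.} Compare $S_\eps$ with $S_\eps^{m'}$, then with $\widetilde S_\eps^{m'}$, and then with $\widetilde S_\eps^m$. Letting $m'\to\infty$ and using \eqref{eq:isometry} and \eqref{eq:lindeberg}, we get
\[
|\E f(S_\eps)-\E f(\widetilde S_\eps^m)|\le C\tau^{1/8}+C\|S_\eps-S_\eps^m\|_{L^2(\PP)} .
\]
For a fixed partition and fixed $m$, the variable $\widetilde S_\eps^m$ is a fixed polynomial in finitely many Gaussian variables. Their means do not depend on $\eps$, and their covariances converge by Proposition~\ref{prop:Q}. So $\E f(\widetilde S_\eps^m)$ converges as $\eps\to0$, to a number that does not depend on $\rho$. By \eqref{eq:trunc}, for large $m$ every limit point of $\E f(S_\eps)$ is within $2C\tau^{1/8}$ of this number. As $\tau$ is arbitrary, $\E f(S_\eps)$ converges, and its limit does not depend on $\rho$. The family $(S_\eps)$ is bounded in $L^1(\PP)$, hence tight, and the proposition follows.
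\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:fdd} and the Cram\'er--Wold device give joint convergence of any finite collection of the variables $Z_{s,t}(\varphi,\psi)$. The random measures $Z_{s,t}$ have a mean that does not depend on $\eps$, so they are tight, and they are determined by product test functions. Thus they converge jointly in law to measures $Z^\theta_{s,t}$, which inherit independence. For $s<r<t$ and $\varphi,\psi\in\mathcal C_{\mathrm c}$,
\[
\E\Big|Z_{s,t}(\varphi,\psi)-\sum_{i\le m}Z_{s,r}(\varphi,e_i)Z_{r,t}(e_i,\psi)\Big|^2=\big\langle\varphi^{\otimes2},Q^\eps_{r-s}(1-\Pi_m)^{\otimes2}Q^\eps_{t-r}\psi^{\otimes2}\big\rangle .
\]
Let $\eps\to0$, using Fatou's lemma and Proposition~\ref{prop:Q}, and then let $m\to\infty$. We obtain
\begin{equation}\label{eq:CK}
Z^\theta_{s,t}(\varphi,\psi)=\sum_iZ^\theta_{s,r}(\varphi,e_i)Z^\theta_{r,t}(e_i,\psi)\qquad\text{in }L^2(\PP).
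\end{equation}
This proves (2).

Now let $\underline u\ge0$ be bounded, and let $\psi\in\mathcal C_{\mathrm c}^\infty$. Replacing $\underline u$ by $\underline u\one_{[-n,n]}$ changes $\langle u_\eps(t),\psi\rangle$ by at most $\langle\underline u\one_{[-n,n]^{\mathrm c}},P_t|\psi|\rangle$ in $L^1(\PP)$. This tends to $0$ as $n\to\infty$, uniformly in $\eps$. So the finite-dimensional distributions of $u_\eps$ converge. Next,
\[
\langle u_\eps(t+\tau)-u_\eps(t),\psi\rangle=\langle\underline u,Z_{0,t}(Z_{t,t+\tau}-P_\tau)\psi\rangle+Z_{0,t}(\underline u,P_\tau\psi-\psi),
\]
and $\|P_\tau\psi-\psi\|_{L^1\cap L^\infty}\le C\tau$. By the time-reversed form of \eqref{eq:fourth}, this increment has fourth moment at most $C\tau^{3/2}$ on bounded time intervals. Kolmogorov's criterion shows that $\langle u_\eps(\cdot),\psi\rangle$ is tight for each $\psi$. For nonnegative measures, this implies tightness in $\mathcal C([0,\infty);\mathcal M)$, and (1) follows.

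By \eqref{eq:fourth}, the first two moments pass to the limit. So the formulas in (3) follow from Lemma~\ref{lem:var}, time reversal and bilinearity. For nonzero $\varphi\ge0$ and $t>0$, the variable $\langle u^\theta(t),\varphi\rangle$ is nonnegative and has positive variance, so it is not Gaussian. Part (4) follows from \eqref{eq:scaling} and \eqref{eq:bprops}. The asymptotics \eqref{eq:basymp} were obtained in Section~\ref{sec:two}.
\end{proof}

\section{The phase transition}\label{sec:transition}

Put $W_t(x)=Z_{0,t}1(x)$ and $W_t=W_t(0)$. This is a nonnegative martingale of mean one. For each $t$ it has the law of $u_\eps(t,0)$ with $\underline u=1$. We write $\varphi_L=L^{-1}\one_{[0,L]}$.

\subsection{The critical point}

\begin{prop}\label{prop:critical}
Let $\alpha\in(\alpha_0,1)$ and $\eps=1$. If $b<b_c$, then $W_t$ is bounded in $L^2(\PP)$. If $b=b_c$, then $W_t\to0$ almost surely.
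\end{prop}

\begin{proof}
If $b<b_c$, then \eqref{eq:bdef} holds with $\eps=1$ and some $\theta<0$. By \eqref{eq:D}, $D_1(\lambda,0)\to-\theta>0$ as $\lambda\downarrow0$. By Lemma~\ref{lem:U}, $\overline U$ has finite mass. Hence $\E W_t^2=1+\int_0^th_r(0)\,\dif r$ is bounded.

Let $b=b_c$. We first recall the usual zero-one law. Put $W^s_\infty(y)=\liminf_{n\to\infty}Z_{s,n}1(y)$. Its mean $z$ does not depend on $s$ or $y$. Fatou's lemma gives $W_\infty\ge Z_{0,s}W^s_\infty(0)$, where $W_\infty=\lim W_t$. Both sides have mean $z$, so they are equal. Therefore the conditional expectation of $W_\infty$ given the noise up to time $s$ is $zW_s$. Letting $s\to\infty$ gives $W_\infty=zW_\infty$, so $z\in\{0,1\}$.

Suppose that $z=1$. Then $W_t\to W_\infty$ in $L^1(\PP)$. By stationarity and \eqref{eq:varbound}, for $L^\alpha\ge t$,
\[
\E|Z_{0,L^\alpha}(\varphi_L,1)-1|\le\E|W_{L^\alpha}-W_t|+\big(tU([0,t])/L\big)^{1/2}.
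\]
Letting $L\to\infty$ and then $t\to\infty$ shows that $Z_{0,L^\alpha}(\varphi_L,1)\to1$ in probability. By \eqref{eq:scaling}, this variable has the law of $Z_{0,1}(\varphi_1,1)$ in the model with $\eps=1/L$ and $b=b_c=b_\eps(0)$. Its fourth moment is bounded by \eqref{eq:fourth}, and its variance has a positive limit by Lemma~\ref{lem:var}. This is a contradiction, so $z=0$.
\end{proof}

\subsection{Extinction for large $\theta$}

\begin{lem}\label{lem:extinct}
We have $\displaystyle\lim_{\theta\to\infty}\limsup_{\eps\to0}\E Z_{0,1}(\varphi_1,1)^{3/4}=0$.
\end{lem}

\begin{proof}
We will find a $c\in(0,1)$ such that, for every $n\in\mathbf N$ and every bounded probability density $\varphi$, the variable $Z=Z_{0,2n}(\varphi,1)$ satisfies
\begin{equation}\label{eq:goal}
\limsup_{\theta\to\infty}\limsup_{\eps\to0}\E Z^{3/4}\le(1-c)^{3n/4}.
\end{equation}
This suffices. Indeed, take $\varphi=\varphi_{(2n)^{1/\alpha}}$, rescale by \eqref{eq:scaling} and \eqref{eq:bprops}, and let $n\to\infty$.

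Write $\beta_\theta^2=b_\eps(\theta)\eps^{1-\alpha}$. For $\theta>0$, realize the noise as $\beta_\theta\xi=\beta_0\xi'+\beta''\xi''$, with independent white noises $\xi',\xi''$. Put $a=\beta_0^2-\beta_{-1}^2$. By \eqref{eq:bprops}, $\beta''/\sqrt a\to\sqrt\theta$ as $\eps\to0$.

Let $\widetilde\PP$ be the measure with density $Z$ with respect to $\PP$. For any event $\mathcal A$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\E Z^{3/4}\le\PP(\mathcal A)^{1/4}+\widetilde\PP(\mathcal A^{\mathrm c})^{3/4}.
\end{equation}
By the Cameron--Martin theorem, $\widetilde\PP$ can be realized as follows. Take independent white noises and an independent path $X^0$ with initial density $\varphi$. Then $\xi'$ and $\xi''$ are these noises plus the drifts $\beta_0\rho_\eps(\cdot-X^0)$ and $\beta''\rho_\eps(\cdot-X^0)$, respectively.

Fix $L\ge1$. For $1\le k\le n$, let $J_k=[2k-1,2k]$. For $E\subset\R$, let $\nu_k^E$ be the measure on paths over $J_k$ obtained by starting from Lebesgue measure on $E$ and weighting by $\mathcal E_{J_k}$, formed with the noise $\beta_0\xi'$. Write $\nu_k=\nu_k^{[-L,L]}$, and define
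\[
\mathcal T_k=\sqrt a\int\!\!\int_{J_k}\xi''_\eps(r,X_r)\,\dif r\,\nu_k(\dif X),\qquad O_{ij}=a\int_{J_k}R_\eps(X^i_r-X^j_r)\,\dif r .
\]
In the rest of the proof, $\ell_{ij}$ denotes $\ell_{\{i,j\}}(J_k)$ at $\theta=0$. Then $\ell_{ij}-O_{ij}$ is the same quantity at $\theta=-1$, and for small $\eps$, $\ell_{ij}+O_{ij}$ is at most the same quantity at $\theta=2$. Since $O_{ij}\le\e^{O_{ij}}$, \eqref{eq:mom} bounds the expectation of $\e^{\sum\ell_{ij}}$ times any product of distinct $O_{ij}$, whenever the positions at time $2k-1$ have bounded densities.

Under $\PP$, the second moment of $\mathcal T_k$ is the integral of $\sE[O_{12}\e^{\ell_{12}}]$ over starting points in $[-L,L]^2$. Under $\widetilde\PP$,
\[
\mathcal T_k=\mathcal T_k^0+\frac{\beta''}{\sqrt a}\int O_{01}\,\nu_k(\dif X^1),
\]
where $\mathcal T^0_k$ is formed with $\xi''$ minus its drift. The second moment of $\mathcal T_k^0$ is the corresponding integral of $\sE[O_{12}\e^{\ell_{01}+\ell_{02}+\ell_{12}}]$. Hence
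\begin{equation}\label{eq:Tk}
\E\mathcal T_k^2+\widetilde\E(\mathcal T_k^0)^2\le C_L,
\end{equation}
with $C_L$ independent of $k$, $\theta$ and small $\eps$.

Now put $E_k=X^0_{2k-2}+[0,1]$ and $Y_k=\int O_{01}\,\nu_k^{E_k}(\dif X^1)$. Under $\widetilde\PP$ the $Y_k$ are independent and identically distributed, because $X^0$ and the noise have stationary independent increments and the noise is translation invariant. Their law does not depend on $\theta$, $\varphi$, $n$ or $L$. Since $O_{01}\ge1-\e^{-O_{01}}$,
\[
\widetilde\E Y_k=\sE_{p_1,\varphi_1}[O_{01}\e^{\ell_{01}}]\ge\sE_{p_1,\varphi_1}[\e^{\ell_{01}}-\e^{\ell_{01}-O_{01}}].
\]
By Lemma~\ref{lem:var}, the right side converges to
\[
\int_0^1\langle p_1,P_{2s}\varphi_1\rangle(F_0-F_{-1})(1-s)\,\dif s>0 .
\]
Also $\widetilde\E Y_k^2=\sE_{p_1,\varphi_1,\varphi_1}[O_{01}O_{02}\e^{\ell_{01}+\ell_{02}+\ell_{12}}]\le C$. The Paley--Zygmund inequality gives a $c\in(0,1)$ with $\widetilde\PP(Y_k\ge c)\ge c$ for all small $\eps$.

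Take $\mathcal A=\{\max_k\mathcal T_k>\theta^{1/4}\}$. By \eqref{eq:Tk}, $\PP(\mathcal A)\le nC_L\theta^{-1/2}$. Suppose that $\mathcal A$ fails, that all $E_k$ lie in $[-L,L]$, and that all $|\mathcal T_k^0|\le\theta^{1/4}$. Then $(\beta''/\sqrt a)Y_k\le2\theta^{1/4}$ for every $k$. For large $\theta$ and small $\eps$, this forces every $Y_k<c$. Thus
\[
\widetilde\PP(\mathcal A^{\mathrm c})\le(1-c)^n+\sP_\varphi\Big(\max_k|X^0_{2k-2}|>L-1\Big)+nC_L\theta^{-1/2}.
\]
Insert these bounds in \eqref{eq:holder}, and let $\eps\to0$, $\theta\to\infty$ and $L\to\infty$, in this order. This proves \eqref{eq:goal}.
\end{proof}

\subsection{The Lyapunov exponent}

\begin{prop}\label{prop:lyap}
There are $\theta>0$ and $C<\infty$ such that, for each small $\eps$ and $b=b_\eps(\theta)$,
\[
\lim_{t\to\infty}\PP(\e^{-Ct}\le W_t\le\e^{-t/2})=1 .
\]
\end{prop}

\begin{proof}
For the upper bound, average out the noise in the intervals $[2i-2,2i-1]$. By Jensen's inequality,
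\[
\E W_{2N}^{3/4}\le\E\big[(P_1Z_{1,2}P_1Z_{3,4}\cdots P_1Z_{2N-1,2N}1)(0)\big]^{3/4}.
\]
Put $\one_j=\one_{[j,j+1)}$ and $\bar p(j)=(1+|j|)^{-1-\alpha}$. By \eqref{eq:kernel}, the bracket is at most
\[
\sum_{j_1,k_1,\dots,j_N,k_N\in\mathbf Z}\ \prod_{i=1}^NC\bar p(j_i-k_{i-1})\,Z_{2i-1,2i}(\one_{j_i},\one_{k_i}),\qquad k_0=0 .
\]
Since $x\mapsto x^{3/4}$ is subadditive and $\sum_j\bar p(j)^{3/4}<\infty$, independence gives
\[
\E W_{2N}^{3/4}\le\Big(C\sum_{k\in\mathbf Z}\E Z_{0,1}(\one_0,\one_k)^{3/4}\Big)^N,
\]
with $C$ independent of $\theta$. The $k$th term is at most $C\bar p(k)^{3/4}$ by Jensen's inequality, and it is also at most $\E Z_{0,1}(\varphi_1,1)^{3/4}$. By Lemma~\ref{lem:extinct}, we can fix $\theta>0$ so that the quantity in parentheses is at most $1/\e$ for all small $\eps$. As $\E W_t^{3/4}$ is nonincreasing in $t$, we get $\E W_t^{3/4}\le\e^{-\lfloor t/2\rfloor}$. Markov's inequality gives $\PP(W_t>\e^{-t/2})\to0$.

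For the lower bound we use a single long jump. Put $L=\e^{2\lambda_0t}$. By \eqref{eq:varbound}, $\Var Z_{1,t}(\varphi_L,1)\le\delta t\e^{-\lambda_0t}$. By \eqref{eq:kernel}, $p_1\ge cL^{-\alpha}\varphi_L$. So with probability tending to one,
\[
Z_{1,t}(p_1,1)\ge\tfrac c2\e^{-2\lambda_0t}.
\]
Now $W_t=Z_{1,t}(p_1,1)\int\mathcal E_{[0,1]}\,\dif\nu$, where $\nu$ is the law of the path from $0$, weighted by $\mathcal E_{[1,t]}$ and normalized. Jensen's inequality bounds the logarithm of the last integral from below by $\int\log\mathcal E_{[0,1]}\,\dif\nu$. Since $\nu$ is independent of the noise on $[0,1]$, this variable is bounded in $L^1(\PP)$ uniformly in $t$, for fixed $\eps$. The lower bound follows with $C=3\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transition}]
Fix $\theta$ as in Proposition~\ref{prop:lyap}. For $b$ slightly larger than $b_c$, define $\eps$ by \eqref{eq:bdef}. Explicitly,
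\[
\eps^{1-\alpha}=\frac1\theta\left(\frac1{\mu(b_c)}-\frac1{\mu(b)}\right)\quad(\alpha<1),\qquad\eps=\e^{-2\pi\theta-2\pi/\mu(b)}\quad(\alpha=1).
\]
Since $\mu'\in[\frac12,2]$ and $1/\mu(b)=1/b+O(1)$, the ratio $\eps^\alpha/r(b)$ is bounded above and below by positive constants as $b\downarrow b_c$. By \eqref{eq:scaling}, $u(t,0)$ has the law of $W_{\eps^\alpha t}$ in the model with this $\eps$. So (2) follows from Proposition~\ref{prop:lyap}.

Increasing $b$ amounts to adding an independent noise, and averaging out that noise recovers the original $W_t$. By Jensen's inequality, $\E u(t,0)^{3/4}$ is therefore nonincreasing in $b$. The variables $u(t,0)^{3/4}$ are uniformly integrable, so convergence to $0$ in probability at one value of $b$ implies it at all larger values. Part (1) now follows from Proposition~\ref{prop:critical} if $\alpha<1$, and from part (2) if $\alpha=1$.
\end{proof}

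\end{document}
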